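# The sparsity threshold for root-$n$ inference on a regression coefficient, and the minimax rate beyond it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study confidence intervals for one coefficient of an $s$-sparse Gaussian linear model with $n$ observations, $p\ge(1+\epsilon)n$ covariates and an unknown, well-conditioned design covariance. The minimax length was known when $s$ is polynomially smaller than $\sqrt p$. We remove this restriction. First, intervals of length $O(n^{-1/2})$ exist if and only if $s\log(ep/n)=O(\sqrt n)$. Second, we determine the minimax length up to logarithmic factors whenever $s\log p\le n^{1-\epsilon}$. When $p\asymp n$ it has three phases: $n^{-1/2}$, then $s/n$, then $s^{\omega/2}/\sqrt n$, where $\omega\in(0,1)$ is an explicit function of $p/n$ and the condition number.

## 1. Problem and results

We observe $y=X\beta+\varepsilon$. The $n$ rows of $X$ are independent $N(0,\Sigma)$ vectors in $\mathbb R^p$, and $\varepsilon\sim N(0,\sigma^2I)$ is independent of $X$. Fix $\kappa>1$ and $\alpha\in(0,1/2)$, and let
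$$\Theta=\{(\beta,\Sigma,\sigma):\ \|\beta\|_0\le s,\ \ \kappa^{-1}I\preceq\Sigma\preceq I,\ \ 0<\sigma\le1\}.$$
Up to rescaling, this is the class of Cai and Guo [4]. Let $\mathcal L=\mathcal L(n,p,s)$ be the infimum of the worst-case expected length over all intervals, possibly randomized, that cover $\beta_1$ with probability at least $1-\alpha$ throughout $\Theta$.

For $\gamma=p/n>1$, put
$$w_\pm=(\sqrt\gamma\pm1)^2,\qquad t_0=\frac{\gamma}{\kappa-1}-\frac1\kappa,\qquad Q(w)=(w+t_0)(w_--w)(w_+-w),$$
$$\omega=\omega(\gamma,\kappa)=\int_0^{w_-}\frac{dw}{\sqrt{Q(w)}}\bigg/\int_{-t_0}^{w_-}\frac{dw}{\sqrt{Q(w)}}\in(0,1).$$

### Previous results

- The debiased Lasso [10, 17, 19] gives root-$n$ inference when $s=o(\sqrt n/\log p)$. Shinkyu and Sueishi [16] weakened this to $s=o(\sqrt{n/\log p})$ when $p=O(n)$. Larger $s$ is allowed if $\Sigma$ is known or $\Sigma^{-1}$ is sparse [1, 3, 11].
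- Cai and Guo [4] proved $\mathcal L\asymp n^{-1/2}+s\log(p)/n$ for $s\le c\min\{p^a,n/\log p\}$ with $a<1/2$. The related lower bounds in [11, 14, 18] also require $s$ to be polynomially smaller than $\sqrt p$. When $p\asymp n$, they give nothing beyond $n^{-1/2}$ for $\beta_1$.
- For $p\asymp n$, Lu [13] recently solved the *dense* problem, in which sparsity is replaced by $\|\beta\|_2\le1$. The minimax root mean squared error there is of order $n^{-(1-\omega)/2}$. That theorem gives no lower bound for sparse $\beta$.

### New results

Fix $\epsilon\in(0,1)$. Throughout, $\ell=\log n$ and $L=\log(ep/n)$.

**Theorem 1 (the threshold).** *For any sequences with $p\ge(1+\epsilon)n$ and $2\le s\le p$,*
$$\mathcal L=O(n^{-1/2})\quad\Longleftrightarrow\quad s\log(ep/n)=O(\sqrt n).$$

**Theorem 2 (the rate).** *Suppose $p\ge(1+\epsilon)n$, $s\ge2$ and $s\log p\le n^{1-\epsilon}$. Define*
$$r_n=\frac1{\sqrt n}+\min\left\{\frac{s\log p}{n},\ \frac{(s\log p)^{\omega/2}}{\sqrt n}\right\}.$$
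*Then $\ell^{-13}r_n\lesssim\mathcal L\lesssim\ell^{5/2}r_n$. If $p/n$ is bounded, this holds for all $2\le s\le n/\ell^6$.*

For fixed $\gamma>1$ the picture is as follows, up to logarithms.

| Sparsity | Minimax length |
|---|---|
| $s\le n^{1/2}$ | $n^{-1/2}$ |
| $n^{1/2}\le s\le n^{1/(2-\omega)}$ | $s/n$ |
| $n^{1/(2-\omega)}\le s\le n/\ell^6$ | $s^{\omega/2}/\sqrt n$ |

Thus the debiased-Lasso rate remains optimal polynomially far beyond $\sqrt p$, and then ceases to be optimal. For $p=2n$ and $\kappa=4$ we have $\omega\approx0.37$, and the second transition is near $s=n^{0.61}$. The last phase ends at Lu's dense rate.

The theorems follow from three propositions.

**Proposition A.** *Suppose $p\ge n$ and $s\log p\le n^{1-\epsilon}$. There are polynomial-time statistics $\hat\beta_1,\hat v$, not depending on $s$, such that uniformly over $\Theta$,*
$$\hat\beta_1-\beta_1=\sigma\hat vZ+O_P(sL/n),\qquad Z\sim N(0,1),$$
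*and $\hat v\asymp n^{-1/2}$ with probability tending to one. Hence $\mathcal L\lesssim n^{-1/2}+sL/n$.*

In particular, for $p=O(n)$ and fixed $\sigma$, asymptotic normality holds for all $s=o(\sqrt n)$.

In the next two propositions, $\gamma$ lies in a compact subset of $(1,\infty)$ and $2\le s\le n/\ell^6$.

**Proposition B.** $\ \mathcal L\lesssim \ell^{5/2}s^{\omega/2}/\sqrt n$.

**Proposition C.** *Even if $\sigma=1$ is known,*
$$\mathcal L\gtrsim\min\left\{\frac{s}{n\log(e+s^2/n)},\ \frac{s^{\omega/2}}{\ell^{12}\sqrt n}\right\}.$$

Proposition C is the main contribution. We do not determine the exact logarithmic factors in Theorem 2, and we make no running-time claim for the estimator in Proposition B.

## 2. Preliminaries and deduction of the theorems

Constants may depend on $\kappa,\alpha,\epsilon$ and, where relevant, on the compact set containing $\gamma$. We take $n$ large, and "whp" means with probability tending to one, uniformly. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector, the operator norm of a matrix, or the total variation norm of a signed measure.

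The quantity $\mathcal L$ is nondecreasing in $s$. It is also nondecreasing in $p$, since one can append independent noise covariates. We use two standard facts.

**(F1)** If $Z$ is an $N\times k$ standard Gaussian matrix with $k\le N$, its singular values lie within $\sqrt k+u$ of $\sqrt N$ with probability at least $1-2e^{-u^2/2}$ [8]. For fixed $H$, the Chevet–Gordon inequality gives $E\|HZ\|\le\|H\|_F+\sqrt k\|H\|$.

**(F2)** With $N\to\infty$ observations and $s\log p=o(N)$, the Lasso with penalty $C\sqrt{\log(p)/N}$ has Euclidean error $O(\sqrt{s\log(p)/N})$ whp [2, 15].

**Lemma 1.** *Let $\eta_0=(1-2\alpha)/8$. Suppose two priors fix $\beta_1$ at values $\theta_+$ and $\theta_-$, each gives mass at least $1-\eta_0$ to $\Theta$, and the two laws of the data have total variation distance at most $2\eta_0$. Then $\mathcal L\ge4\eta_0|\theta_+-\theta_-|$.*

*Proof.* Condition both priors on $\Theta$. The distance is then at most $4\eta_0$. Under either law, a valid interval contains both values with probability at least $1-2\alpha-4\eta_0=4\eta_0$. ∎

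The next lemma is the classical construction of [4, 14], with the logarithm retained.

**Lemma 2.** *For $2\le s\le p$, we have $\mathcal L\gtrsim n^{-1/2}+\min\{1,(s/n)\log(1+p/s^2)\}$.*

*Proof.* The first term follows by comparing $\beta=0$ with $\beta=cn^{-1/2}e_1$.

For the second, put $k=s-1$ and $q=p-1$. Under the null, let $(x_1,x_{-1},y)$ be standard Gaussian. Under the alternative, change only $\operatorname{Cov}(x_{-1},x_1)=\operatorname{Cov}(x_{-1},y)=v$. Here $v$ equals $a$ on a uniformly random $k$-set and zero elsewhere, and
$$a^2=\min\{c/k,\ \log(1+cq/k^2)/(4n)\}.$$
Then $\beta_1=-\|v\|^2/(1-\|v\|^2)$, $\beta_{-1}=(1-\beta_1)v$ and $\sigma\le1$. For small $c$, multiplying the covariates by $\kappa^{-1/4}$ puts both hypotheses in $\Theta$.

Let $v'$ be an independent copy of $v$. Comparing the hypergeometric overlap of the supports with a binomial variable gives
$$1+\chi^2=E(1-2\langle v,v'\rangle)^{-n}\le Ee^{4n\langle v,v'\rangle}\le\exp\{(k^2/q)(e^{4na^2}-1)\}\le e^c.$$
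Apply Lemma 1. ∎

**Proof of Theorem 1.** If $sL=O(\sqrt n)$, then $s\log p=O(\sqrt n\,\ell)$ and Proposition A applies.

Conversely, suppose $sL/\sqrt n\to\infty$ along a subsequence. Along a further subsequence, one of two cases holds.

- If $s=O(\sqrt n)$, then $\log(1+p/s^2)\gtrsim L$, and Lemma 2 gives $\sqrt n\,\mathcal L\to\infty$.
- If $s/\sqrt n\to\infty$, decrease $p$ to $\lceil(1+\epsilon)n\rceil$ and $s$ to $\min\{s,\lfloor n^{2/3}\rfloor\}$. Proposition C gives $\sqrt n\,\mathcal L\to\infty$. ∎

**Proof of Theorem 2.** For bounded $\gamma$ and $s\log p\le n^{1-\epsilon}$, combine Propositions A–C and Lemma 2. To extend the range to $s\le n/\ell^6$, decrease $\epsilon$ so that the minimum in $r_n$ is its second term whenever $s\log p>n^{1-\epsilon}$. Proposition A is not needed in that range.

As $\gamma\to\infty$ we have $\omega\to1$. Indeed, after rescaling $w$ by $\gamma$, the points $w_\pm$ merge. The integral over $[0,w_-]$ then diverges, while the integral over $[-t_0,0]$ stays bounded. Choose an integer $\gamma_*\ge2$ such that $\omega\ge1-\epsilon$ for $\gamma\ge\gamma_*$. For such $\gamma$ and $1\le x\le n^{1-\epsilon}$,
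$$x/n\le n^{-\epsilon^2/2}x^{\omega/2}/\sqrt n.$$
So the minimum in $r_n$ is its first term, and Proposition A gives the upper bound. If $p\le n^3$, Proposition C in dimension $\gamma_*n$ gives $\mathcal L\gtrsim s/(n\ell)$. If $p>n^3$, Lemma 2 gives $\mathcal L\gtrsim s\log(p)/n$. ∎

## 3. Proof of Proposition A

We select a set of order $n$ covariates by stagewise screening, in the spirit of [9]. We then project them out and apply the node-wise Lasso with a small penalty, as in [16].

For $S\subset\{1,\dots,p\}$ and $x\sim N(0,\Sigma)$, let
$$V(S)=\operatorname{Var}(x^\top\beta\mid x_S)=\beta_{S^c}^\top\tilde\Sigma\beta_{S^c},\qquad\tilde\Sigma=\operatorname{Cov}(x_{S^c}\mid x_S).$$
The spectrum of $\tilde\Sigma$ lies in $[1/\kappa,1]$, and $V$ is nonincreasing in $S$.

To *partial out* $S$ from a batch of $N+|S|$ observations, express the data in an orthonormal basis of the orthogonal complement of the columns $X_S$. Choose the basis as a function of $X_S$. If $S$ is independent of the batch, the result $(\tilde X,\tilde y)$ is a sample of size $N$ from the model $(\beta_{S^c},\tilde\Sigma,\sigma)$.

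**Screening.** Run the Lasso on $\lfloor n/4\rfloor$ observations, and let $S_0$ index its $\lfloor n^{1-\epsilon}\rfloor$ largest coefficients in absolute value. Then $\|\beta_{S_0^c}\|$ is at most twice the Lasso error, so $V(S_0)\le1$ whp. Condition on such an $S_0$.

Put $T=\lceil2\kappa\ell\rceil$, $b=e^{\epsilon/(4\kappa)}$ and $c_1=(1-1/b)/8$. For $1\le t\le T$, let
$$n_t=\lfloor c_1nb^{t-T}\rfloor,\qquad k_t=\lfloor c_1n_t\rfloor.$$
At stage $t$, take $n_t$ new observations and partial out $S_{t-1}$. Let $I$ index the $k_t$ largest entries of $\hat\mu=\tilde X^\top\tilde y/N$ in absolute value, and set $S_t=S_{t-1}\cup I$. These choices give
$$\textstyle\sum_t n_t\le n/8,\qquad n_1\gtrsim n^{1-\epsilon/2},\qquad |S_{t-1}|\le n_t/2,\qquad |S_T|\le n/4.$$

Fix a stage and condition on the past. Write $V=V(S_{t-1})$, $\mu=E\hat\mu=\tilde\Sigma\beta_{S_{t-1}^c}$, $e=\hat\mu-\mu$ and $J=\operatorname{supp}\beta\setminus S_{t-1}$. We have $\|\mu\|^2\le V$. Also $V=\mu_J^\top\beta_J\le\|\mu_J\|\sqrt{\kappa V}$, so $\|\mu_J\|^2\ge V/\kappa$. Therefore
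$$V(S_t)=V-\mu_I^\top\tilde\Sigma_{II}^{-1}\mu_I\le V-\|\mu_I\|^2\le(1-1/\kappa)V+\|\mu_{J\setminus I}\|^2.$$
Every unselected entry satisfies $\hat\mu_j^2\le\|\hat\mu_I\|^2/k_t$. Hence
$$\|\mu_{J\setminus I}\|^2\le2\|e_J\|^2+4s(V+\|e_I\|^2)/k_t.$$

Bernstein's inequality gives $P(|e_j|>u)\le2e^{-cn_t\min(u^2,u)}$, so $E\|e_J\|^2\lesssim s/n_t$. For any $u>0$,
$$\|e_I\|^2/k_t\le u^2+k_t^{-1}\textstyle\sum_j(e_j^2-u^2)_+.$$
Taking $u^2=C\log(ep/k_t)/n_t$ shows that the expectation of the left side is $O(u^2)$. Since $s/k_t\to0$, we obtain
$$EV(S_t)\le\Big(1-\frac1{2\kappa}\Big)EV(S_{t-1})+\frac{Cs(L+T-t)b^{T-t}}n.$$
Now $b(1-\frac1{2\kappa})<1$ and $(1-\frac1{2\kappa})^T\le1/n$. Iterating gives $EV(S_T)\lesssim sL/n$, and so
$$\|\beta_{S_T^c}\|_1\le\sqrt{s\kappa V(S_T)}=O_P\big(s\sqrt{L/n}\big).\tag{1}$$

**Estimation.** Partial out $S_T\setminus\{1\}$ from the remaining observations. This leaves $N\ge n/4$ rows. With $\lambda=\sqrt{L/n}$, let $\hat u$ minimize
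$$\|\tilde X_1-\tilde X_{-1}u\|^2/(2N)+\lambda\|u\|_1,$$
and let $r$ be the residual vector. The optimality conditions give $\|\tilde X_{-1}^\top r\|_\infty\le N\lambda$, with equality at active coordinates, and $r^\top\tilde X_1\ge\|r\|^2$.

Let $k=\lfloor cn/L\rfloor$ with $c$ small. By (F1) and a union bound, whp every $k$-column submatrix of $\tilde X$ has all singular values of order $\sqrt n$. If $\|\hat u\|_0<k$, this gives $\|r\|\gtrsim\sqrt n$ directly. Otherwise, any $k$ active coordinates give $N\lambda\sqrt k\lesssim\sqrt n\|r\|$, and again $\|r\|\gtrsim\sqrt n$. This dichotomy is due to [16].

Set
$$\hat\beta_1=\frac{r^\top\tilde y}{r^\top\tilde X_1},\qquad\hat v=\frac{\|r\|}{r^\top\tilde X_1}.$$
Then $1/\|\tilde X_1\|\le\hat v\le1/\|r\|$, so $\hat v\asymp n^{-1/2}$ whp. Given $\tilde X$, the noise term is exactly $N(0,\sigma^2\hat v^2)$. The bias is at most $N\lambda\|\beta_{S_T^c}\|_1/\|r\|^2$, which is $O_P(sL/n)$ by (1). ∎

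## 4. Two approximation lemmas

From now on $\gamma$ lies in a compact subset of $(1,\infty)$. Let $F=[w_-,w_+]$, the Marchenko–Pastur support, and let $1<M\le n$.

For $\delta\in\{0,\ell^{-2}\}$, put $E_\delta=[-1/\delta,-t_0-\delta]$, where $E_0=(-\infty,-t_0]$. Define
$$Q_\delta(w)=(1+\delta w)(w+t_0+\delta)(w_--w)(w_+-w).$$
Off $E_\delta\cup F$, this polynomial has a holomorphic square root that is positive between the two intervals. The root has imaginary boundary values on both intervals. Set
$$\Gamma(w)=\int_w^{w_-}\frac{dz}{\sqrt{Q_\delta(z)}}\bigg/\int_{-t_0-\delta}^{w_-}\frac{dz}{\sqrt{Q_\delta(z)}}.$$

The periods of $\Gamma$ are generated by a loop around $F$. They are therefore the integer multiples of $2\pi i/\nu$ for some real $\nu\asymp1$. Hence $\Phi=e^{\nu\Gamma}$ is single-valued and bounded. It is continuous up to each side of the slits and satisfies $\Phi(\bar w)=\overline{\Phi(w)}$.

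The bounded harmonic function $u=\operatorname{Re}\Gamma$ equals $0$ on $F$ and $1$ on $E_\delta$, so $0\le u\le1$. The integral formula also gives
$$u(0)=\omega+O(\delta),\qquad u(w)\lesssim\operatorname{dist}(w,F)^{1/2}.\tag{2}$$
Let $m_0=\lceil\nu^{-1}\log M\rceil$, so that $m_0\lesssim\ell$ and $e^{m_0\nu}\asymp M$.

**Lemma 3.** *There is a real polynomial $P(\zeta)=\sum_{k\le K}a_k\zeta^k$ with $K\lesssim\ell$ such that*
$$|a_k|\lesssim M^\omega\gamma^{-k/2},\qquad\sup_{0\le\zeta\le1-1/\kappa}|1-(1-\zeta)P(\zeta)|\lesssim M^{\omega-1}.$$

*Proof.* Take $\delta=0$ and use Lu's filter [13], $f=\cosh(m_0\nu(1-\Gamma))$. Its boundary values on $E_0$ lie in $[-1,1]$. By reflection it is holomorphic off $F$, including at infinity. Moreover $|f|\lesssim M$ and $f(0)\asymp M^{1-\omega}$.

The map $w(\zeta)=1+\gamma-\zeta-\gamma/\zeta$ sends the disc $|\zeta|<\sqrt\gamma$ onto the complement of $F$ in the Riemann sphere. It sends $1$ to $0$, and $[0,1-1/\kappa]$ onto $E_0\cup\{\infty\}$. Thus
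$$\frac{1-f(w(\zeta))/f(0)}{1-\zeta}$$
is holomorphic and $O(M^\omega)$ in the disc. Cauchy's estimate bounds its Taylor coefficients. Truncating at degree $C\ell$ changes it by at most $1/n$ on $[0,1]$. ∎

**Lemma 4.** *Let $\delta=\ell^{-2}$. There is a real function $\phi(w)=\sum_{j=1}^m a_j/(w+t_j)$, with $m\lesssim\ell$ and all $t_j\ge t_0+\delta$, such that*
$$\|a\|_1\lesssim\ell^2M^{1-\omega},\qquad|\phi(0)|+\sup_{w\in[w_--\delta,\,w_++\delta]}|w\phi(w)-1|\lesssim\ell^3M^{-\omega}.$$

*Proof.* Put $\Psi=\Phi/\Phi(0)$ and $f=(m_0+1)\Psi^{m_0}-m_0\Psi^{m_0+1}$. Then $f(0)=1$, $f'(0)=0$ and $|f|\lesssim\ell M^{u-\omega}$. Integrating counterclockwise closely around $E_\delta$, define
$$\phi_0(w)=\frac1{2\pi i}\oint\frac{f(z)}{z(z-w)}\,dz.$$
Collapsing the contour onto $E_\delta$ gives $\phi_0(w)=\int(w+t)^{-1}\mu(dt)$. Here $\mu$ is a real signed measure on $[t_0+\delta,1/\delta]$ with density $O(\ell M^{1-\omega}/t)$. Thus $\|\mu\|\lesssim\ell^2M^{1-\omega}$.

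Now deform the contour through infinity to the curve at distance $2\delta$ from $F$. On that curve, (2) gives $|f|\lesssim\ell M^{-\omega}$. For $w$ within $\delta$ of $F$, the residue at $z=0$ is $-1/w$, and so
$$\phi_0(w)=1/w+O(\ell M^{-\omega}/\delta).$$
For $w=0$ the residue is $f'(0)=0$, and so $\phi_0(0)=O(\ell M^{-\omega})$.

It remains to discretize $\mu$. Let $W=w_++1$. For $0\le w\le W$ and $t\ge t_0$, the series
$$(w+t)^{-1}=\sum_{k\ge0}(W-w)^k(W+t)^{-k-1}$$
converges at a uniform geometric rate. Apply Carathéodory's theorem to the positive and negative parts of $\mu$. This gives a measure with $O(\ell)$ atoms, no larger norm, and the same integrals of $(W+t)^{-k}$ for $k\le C\ell$. For large $C$, the replacement changes $\phi_0$ by at most $1/n$ on $[0,W]$. ∎

## 5. Proof of Proposition B

Estimating polynomials in $\Sigma$ by U-statistics follows [6, 12]. We need a variance bound with the correct exponential growth in the degree.

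Compute a Lasso estimate $\tilde\beta$ from $\lceil n/\ell\rceil$ observations. By (F2), $h=\beta-\tilde\beta$ satisfies $\|h\|\lesssim\ell\sqrt{s/n}$ whp. Condition on such a $\tilde\beta$. In the remaining $N$ observations, replace $y_i$ by $y_i-x_i^\top\tilde\beta$.

Let $\operatorname{Av}$ denote the average over ordered tuples of distinct indices, and define
$$U_k=\operatorname{Av}\ e_1^\top(I-x_{i_1}x_{i_1}^\top)\cdots(I-x_{i_k}x_{i_k}^\top)\,x_{i_{k+1}}y_{i_{k+1}}.$$
With $H=I-\Sigma$, we have $EU_k=e_1^\top H^k(I-H)h$. Take $M=\sqrt s$ in Lemma 3. The estimator $\tilde\beta_1+\sum_{k\le K}a_kU_k$ then has bias $O(\|h\|M^{\omega-1})=O(\ell M^\omega/\sqrt n)$. By Minkowski's and Chebyshev's inequalities, it suffices to prove
$$\operatorname{sd}(U_k)\lesssim\ell^{3/2}\gamma^{k/2}/\sqrt n\qquad(k\le K).\tag{3}$$

Write $x_i=Sz_i$ and $y_i=v^\top z_i$, where $z_i\sim N(0,I_{p+1})$, $S=[\Sigma^{1/2},0]$ and $\|v\|\lesssim1$. With $Z_i=z_iz_i^\top-I$,
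$$I-x_ix_i^\top=H-SZ_iS^\top,\qquad x_iy_i=Sv+SZ_iv.$$
Let $\rho^2=(p+2K+1)/(N-K)=\gamma(1+O(1/\ell))$. For $|\zeta|=\rho$, put $R=(\zeta I-H)^{-1}$ and $A=S^\top RS$. Then
$$\|A\|\le\max_{0\le x\le1}\frac{x}{\rho-1+x}=\frac1\rho.$$

Expand $U_k$ in the $Z_i$, and collect powers of $H$ using $R=\sum_j\zeta^{-j-1}H^j$. This writes $U_k-EU_k$ as a signed sum of $2k+1$ integrals $\frac1{2\pi i}\oint_{|\zeta|=\rho}\zeta^kT_j\,d\zeta$, where
$$T_j=\operatorname{Av}\ b^\top Z_{i_1}AZ_{i_2}\cdots AZ_{i_j}b',\qquad1\le j\le k+1.$$
The vectors $b=S^\top Re_1$ and $b'\in\{v,Av\}$ have bounded norm.

In $E|T_j|^2$, only pairs of tuples with the same underlying set contribute. Since $E(Z_{ab}Z_{cd})=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$, the quantity $N(N-1)\cdots(N-j+1)\,E|T_j|^2$ is a sum of $2^jj!$ contractions. Each contraction identifies the $2j$ matrix indices in the second factor with those in the first. The links formed by the matrices $A$ then make two open paths and some number $r$ of cycles. The contraction is therefore $O((p+1)^r\rho^{-2(j-1)})$.

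Join the two ends of each factor. The links of the first factor become a fixed perfect matching of $2j$ points. Those of the second become another perfect matching, and their union has at least $r+1$ cycles. The second matching and the image of its first index determine the contraction, so each matching arises at most $2j$ times. By Wick's formula,
$$\sum_{\text{matchings}}(p+1)^{\#\text{cycles}}=E\|z_1\|^{2j}=(p+1)(p+3)\cdots(p+2j-1).$$
Consequently
$$E|T_j|^2\lesssim\frac{j\,(p+2K+1)^{j-1}}{N(N-K)^{j-1}\rho^{2(j-1)}}=\frac jN.$$
Since $\rho^k\lesssim\gamma^{k/2}$ for $k\le K$, this proves (3). ∎

## 6. Proof of Proposition C

The two-point bound $\mathcal L\gtrsim n^{-1/2}$ lets us assume $s\ge\sqrt n$. In this section $d$ denotes the first column of the design, $X$ denotes the other $q=p-1$ columns, and $A=X/\sqrt n$. Set $M=\sqrt s$ and $\delta=\ell^{-2}$, and take $\phi$ from Lemma 4.

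Here is the idea. A nonzero $\beta_1$ correlates the noise in $d$ with the noise in $y$. Suppose the means of $y$ and $d$ given $X$ are $Ab$ and $Bg$, where $AB^\top\approx I$. A correlation between the sparse vectors $b$ and $g$ can then cancel the noise correlation. We would like to take $B=A\phi(A^\top A)$, but the parameters must be drawn before the design. Sections 6.1 and 6.2 show how a random covariance matrix can imitate this dependence on the design.

### 6.1 A covariance prior with a Gaussian posterior

Let $k=\lfloor n/\ell^6\rfloor$ and $K=2mk$, so that $\sqrt{K/n}=o(\delta)$. Let $V$ be the $q\times K$ matrix with columns $v_{ji}/\sqrt n$ and $v'_{ji}/\sqrt n$, for $j\le m$ and $i\le k$. Give it the prior density proportional to
$$\det(I+VV^\top)^{-n/2}\exp\Big\{-\frac12\sum_{j,i}t_j\big(\|v_{ji}\|^2+\|v'_{ji}\|^2\big)\Big\}.$$
Given $V$, draw the rows of $X$ independently from $N(0,(I+VV^\top)^{-1})$.

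The determinant cancels in the joint density. Hence, **given $X$, the vectors $v_{ji},v'_{ji}$ are independent centered Gaussians**, with covariances
$$R_j=(A^\top A+t_jI)^{-1}.$$
The marginal law of $X$ is invariant under right multiplication by orthogonal matrices.

**Lemma 5.** *Whp, the spectrum of $AA^\top$ lies in $[w_--\delta,w_++\delta]$, and $\|V\|^2\le\kappa-1-c\delta$ for a constant $c>0$.*

*Proof.* Write $X=Z(I+VV^\top)^{-1/2}$, where $Z$ is standard Gaussian and independent of $V$. Let $P$ project onto the orthogonal complement of the range of $V$. Then $ZPZ^\top\preceq XX^\top\preceq ZZ^\top$, and (F1) gives the first claim.

Put $t=t_0+\delta$, $R=(A^\top A+tI)^{-1}$ and $\tau=\operatorname{tr}(R)/n$. Let $\tau'$ be the same quantity computed from $Z$. Since $X-Z$ has rank at most $K$, we have $|\tau-\tau'|\le2K/(nt)$. The Sherman–Morrison formula gives
$$\frac qn=t\tau'+\frac1n\sum_{i=1}^n\frac{\tau_i}{1+\tau_i},\qquad\tau_i=z_i^\top\Big(ntI+\sum_{l\ne i}z_lz_l^\top\Big)^{-1}z_i.$$
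The variance formula for Gaussian quadratic forms and the rank-one resolvent bound give $E|\tau_i-\tau'|\lesssim n^{-1/2}$. Therefore
$$t\tau+\frac{\tau}{1+\tau}=\gamma+o_P(\delta).$$
The left side is increasing in $\tau$ with bounded slope. At $\tau=\kappa-1$ it equals $\gamma+(\kappa-1)\delta$, by the definition of $t_0$. Hence $\tau\le\kappa-1-c'\delta$ whp.

Since $R_j\preceq R$, Jensen's inequality and (F1) give
$$E(\|V\|\mid X)\le\sqrt\tau+\sqrt{K/(nt)}.$$
By Gaussian concentration, $\|V\|$ differs from this conditional mean by $O_P(n^{-1/2})$. ∎

Let $\mathcal E$ be the event in the first claim, and put $B=A\phi(A^\top A)$. By Lemma 4 there is a constant $\Lambda\ge1$ such that, on $\mathcal E$,
$$\|A\|^2,\ \|B\|^2,\ \|\phi(A^\top A)\|\le\Lambda,\qquad\|I-AB^\top\|\lesssim\ell^3M^{-\omega}.\tag{4}$$

### 6.2 Imitating a function of the design

Fix $G>0$. For $g\in\mathbb R^q$ with $\|g\|\le G$, put $g'=(G^2-\|g\|^2)^{1/2}e_1$ and
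$$\psi(V,g)=\sum_{j=1}^m\frac{a_j}k\sum_{i=1}^k\big(g^\top v_{ji}+g'^\top v'_{ji}\big)v_{ji}.$$
This definition does not use $X$.

**Lemma 6.** *Let $\Delta=G\|a\|_1\sqrt n/k$. For each fixed $g$ with $\|g\|\le G$, there is a vector $z$ on an enlarged probability space such that*
$$E\|\psi(V,g)-\phi(A^\top A)g-z\|\lesssim\Delta.$$
*Given $X$, the vector $z$ is centered Gaussian. Its covariance has norm $O(\Delta^2)$ and does not depend on $g$.*

*Proof.* Fix $j$, drop it from the notation, and condition on $X$. The variables $\xi_i=g^\top v_i+g'^\top v_i'$ are independent $N(0,\varsigma^2)$, where $\varsigma^2=g^\top Rg+g'^\top Rg'$. Gaussian regression gives $v_i=\xi_iRg/\varsigma^2+v_i^\perp$, with $v_i^\perp$ independent of $\xi$.

Let $\chi=\|\xi\|/\varsigma$, so that $\chi^2$ is chi-squared with $k$ degrees of freedom. With an independent $\zeta\sim N(0,1)$, define
$$w=\|\xi\|^{-1}\sum_i\xi_iv_i^\perp+\zeta Rg/\varsigma.$$
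Then $w\sim N(0,R)$, independently of $\chi$. Put $\bar\varsigma^2=G^2\operatorname{tr}(R)/q$. Direct substitution gives
$$\frac1k\sum_i\xi_iv_i-Rg-\frac{\bar\varsigma}{\sqrt k}w=\Big(\frac{\chi^2-\chi\zeta}k-1\Big)Rg+\Big(\frac{\varsigma\chi}k-\frac{\bar\varsigma}{\sqrt k}\Big)w.$$
The conditional expected norm of the right side is at most
$$C\Big(\frac G{\sqrt k}+\frac{G\sqrt n}k+|\varsigma-\bar\varsigma|\sqrt{\frac nk}\Big).$$

By orthogonal invariance of $X$, we have $E|\varsigma^2-\bar\varsigma^2|\lesssim G^2/(t_j\sqrt n)$. The kernel of $X$ has dimension at least $q-n$, so $\bar\varsigma^2\gtrsim G^2/t_j$. Hence $E|\varsigma-\bar\varsigma|\lesssim G/\sqrt n$, and the expected error is $O(G\sqrt n/k)$.

Now take $z=k^{-1/2}\sum_ja_j\bar\varsigma_jw_j$. Its conditional covariance is $k^{-1}\sum_ja_j^2\bar\varsigma_j^2R_j$, which has the stated properties. ∎

### 6.3 Sparse vectors that imitate a correlation or a shift

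We use moment matching, as in [5]. Hiding a change in the noise law inside a sparse signal appears, for the sequence model, in [7].

Let $J=\lceil\log(e+s^2/n)\rceil$, $r=(J/(2e^3\Lambda))^{1/2}$ and $T=J/r$. Bernstein's inequality for polynomials gives $|P'(0)|\le T\sup_{[-r,r]}|P|$ when $\deg P\le J$. By the Hahn–Banach theorem there is a signed measure $D$ on $[-r,r]$ with $\|D\|\le T$, whose moments $D_i=\int u^iD(du)$ satisfy
$$D_0=0,\qquad D_1=1,\qquad D_2=\dots=D_J=0.$$
Since $|D_i|\le Tr^i$,
$$\sum_{i\ge2}\frac{(2\Lambda)^iD_i^2}{i!}\le T^2\sum_{i>J}e^{-2i}\lesssim e^{-J}.\tag{5}$$

For a small constant $c_0>0$, set
$$\theta=\min\Big\{\frac{c_0s}{nJ},\ \frac{M^\omega}{\ell^{12}\sqrt n}\Big\},\qquad\rho=\frac s{20q},\qquad\lambda=\frac{\theta T^2}\rho,\qquad G=\lambda r\sqrt s.$$
Implicit constants below do not depend on $c_0$. We have $\lambda\lesssim c_0$, so we may assume $\lambda\le1$. Also $G\lesssim\ell^{3/2}\theta n/M$. Together with Lemma 4, these choices give
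$$\Delta\lesssim\ell^{-5/2},\qquad G/\sqrt n\lesssim\sqrt{s\ell/n}\le\ell^{-5/2},\qquad\theta\sqrt n\,e^{-J/2}\le c_0.\tag{6}$$

For a finite positive measure $\Pi$, let $\mathrm{CP}(\Pi)$ be the compound Poisson law with characteristic function $\exp\int(e^{i\langle\xi,x\rangle}-1)\Pi(dx)$. We define two families of random vectors.

- Let $\mu$ be the image of $(\theta/\lambda)D\otimes D$ under $(u,v)\mapsto(u,\lambda v)$. For $t\in[-1,1]$, let $(b^t,g^t)$ have $q$ independent coordinate pairs with law $\mathrm{CP}(|\mu|-t\mu)$.
- For $h\in\mathbb R^q$ with $\|h\|_\infty\le\rho/T$, let $f^h$ have independent coordinates with laws $\mathrm{CP}((\rho/T)|D|+h_lD)$.

All these jump measures are nonnegative and have mass at most $\rho$.

**Lemma 7.** *Fix $X\in\mathcal E$. Let $\varepsilon,\eta$ be independent $N(0,I_n)$ vectors, independent of the vectors above.*

*(i) The two laws of $(Ab^{\pm1}+\varepsilon\pm\theta\eta,\ Bg^{\pm1}+\eta)$ have total variation distance at most $Cc_0+o(1)$.*

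*(ii) The laws of $Af^h+\varepsilon$ and $A(f^0+h)+\varepsilon$ have total variation distance at most $C\|h\|e^{-J/2}$.*

*Proof.* We start with a general bound. Let $\varphi$ be the $N(0,I/2)$ density, and let $P_t$ be a path of laws, each the convolution of $\varphi$ with a probability measure. Suppose the derivative in $t$ of the log characteristic function is $\mathcal G(e^{i\langle\xi,\cdot\rangle})$, for a fixed compactly supported distribution $\mathcal G$. Then $\partial_tP_t=\mathcal G*P_t$, and so
$$\|\partial_tP_t\|_1^2\le\|\mathcal G*\varphi\|_1^2\le\int\frac{(\mathcal G*\varphi)^2}\varphi=\sum_{i\ge0}\frac{2^i}{i!}\|\mathcal G(x^{\otimes i})\|_F^2.\tag{7}$$
The equality follows by expanding $\int\varphi(z-x)\varphi(z-x')\varphi(z)^{-1}dz=e^{2\langle x,x'\rangle}$.

(i) Let $P_t$ be the law of $(Ab^t,Bg^t)$ plus independent Gaussian noise with covariance
$$\begin{pmatrix}1+\theta^2&t\theta\\t\theta&1\end{pmatrix}\otimes I_n\succeq I/2.$$
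The endpoints $t=\pm1$ are the two laws in question. Write $A_l,B_l$ for the columns of $A,B$. On a test function $H(y,d)$,
$$\mathcal G(H)=\theta\sum_{a=1}^n\partial_{y_a}\partial_{d_a}H(0)-\sum_{l=1}^q\int H(uA_l,vB_l)\,\mu(du,dv).$$
The tensor $\mathcal G(y^{\otimes i}\otimes d^{\otimes j})$ vanishes if $ij=0$. For $i=j=1$ it equals $\theta(I-AB^\top)$. In all other cases it equals
$$-\theta\lambda^{j-1}D_iD_j\sum_lA_l^{\otimes i}\otimes B_l^{\otimes j}.$$
The last sum has squared norm
$$\sum_{l,l'}\langle A_l,A_{l'}\rangle^i\langle B_l,B_{l'}\rangle^j\le\Lambda^{i+j-2}\|A^\top A\|_F\|B^\top B\|_F\le n\Lambda^{i+j}.$$
In (7), the $(i,j)$ tensor has weight $2^{i+j}/(i!\,j!)$. By (4)–(6), the distance is at most
$$C\theta\sqrt n\,\big(\ell^3M^{-\omega}+e^{-J/2}\big)\le Cc_0+o(1).$$

(ii) Use the path $A(f^{th}+(1-t)h)+\varepsilon$ for $0\le t\le1$. The moment tensors of $\mathcal G$ of orders $0$ and $1$ vanish. For $i\ge2$ they equal $D_i\sum_lh_lA_l^{\otimes i}$. This is the image of $D_i\sum_lh_le_l^{\otimes i}$ under $A^{\otimes i}$, so its squared norm is at most $D_i^2\Lambda^i\|h\|^2$. Apply (5) and (7). ∎

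### 6.4 The two priors

For each sign, draw the parameters as follows.

1. Draw $V$ as in Section 6.1. Independently draw $(b,g)=(b^{\pm1},g^{\pm1})$.
2. Put $\psi=\psi(V,g)$ if $\|g\|\le G$, and $\psi=0$ otherwise.
3. Let $S=\{l:|\psi_l|>T/\lambda\}$ and $h=\mp\theta\psi\mathbf 1_{S^c}$. Then $\|h\|_\infty\le\theta T/\lambda=\rho/T$. Draw $f^h$.
4. Set $\beta_1=\pm\theta$ and $\beta_{-1}=(b+f^h\mp\theta\psi\mathbf 1_S)/\sqrt n$.

Given the parameters, draw $X$ with row covariance $(I+VV^\top)^{-1}$, and put
$$d=A\psi+\eta,\qquad y=\beta_1d+X\beta_{-1}+\varepsilon,$$
where $\eta,\varepsilon$ are independent standard Gaussian vectors. Given the parameters, this is an i.i.d. sample from a Gaussian linear model with $\sigma=1$.

Construct $z$ by Lemma 6, conditionally on $(b,g)$. If $\|g\|>G$, draw $z$ afresh from the same Gaussian law given $X$. That law does not depend on $g$, so $z$ is independent of $(b,g)$ given $X$.

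**Sparsity.** Let $N_l$ be the number of jumps in $(b_l,g_l)$. The sum $\sum_lN_l^2$ has mean at most $2q\rho=s/10$ and variance $O(s)$. It is therefore at most $s/4$ whp. This gives $\|b\|_0\le s/4$ and, since $|g_l|\le\lambda rN_l$, also $\|g\|\le G$. In the same way, $\|f^h\|_0\le s/4$ whp.

By Lemma 6, (4) and (6),
$$\|\psi-\phi(A^\top A)g\|_\infty=O_P(\Delta\sqrt\ell)=o_P(1),\qquad\|\psi\|/\sqrt n=o_P(\delta).\tag{8}$$
Since $T/\lambda\ge1$, it follows that whp
$$|S|\le\frac{4\lambda^2}{T^2}\|\phi(A^\top A)g\|^2\lesssim\lambda^4s.$$
For small $c_0$ this is at most $s/4$. Thus $\|\beta\|_0\le1+3s/4\le s$ whp.

**Eigenvalues.** By (8), the population covariance of a row of $(d,X)$ is within $o_P(\delta)$ of $\operatorname{diag}(1,(I+VV^\top)^{-1})$ in operator norm. By Lemma 5, the latter matrix has spectrum in $[(\kappa-c\delta)^{-1},1]$ whp.

Multiplying all covariates by $1-c''\delta$, for a small constant $c''>0$, therefore puts the spectrum in $[1/\kappa,1]$ whp. This deterministic rescaling preserves sparsity and total variation distance, and changes $\beta_1$ by a factor $1+o(1)$. After it, both priors give mass $1-o(1)$ to $\Theta$.

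**Indistinguishability.** Under each prior we change the law of the data twice.

First, condition on $(V,X,b,g,\eta)$ and replace $f^h$ by $f^0+h$, where $f^0$ is independent of everything else. By Lemma 7(ii), (6) and (8), the cost in total variation is at most
$$P(\mathcal E^c)+E\min\{1,\ C\theta\|\psi\|e^{-J/2}\}=o(1).$$
The terms in $y$ that involve $\psi$ now cancel, leaving
$$y=Ab+Af^0+\varepsilon\pm\theta\eta,\qquad d=A\psi+\eta.$$

Second, replace $\psi$ by $\phi(A^\top A)g+z$. Conditionally on everything except $(\varepsilon,\eta)$, this shifts the mean of a Gaussian vector whose covariance is at least $I/2$. By Lemma 6, the shift has norm $o_P(1)$, so the cost is again $o(1)$. The data are now $X$ and
$$(y,d)=(Ab^{\pm1}+\varepsilon\pm\theta\eta,\ Bg^{\pm1}+\eta)+(Af^0,\ Az).$$

The law of $X$ is the same for both signs. Given $X$, the last summand is independent of the first and has the same law for both signs. By Lemma 7(i), the two original laws are therefore at distance at most $Cc_0+o(1)$.

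Choose $c_0$ small. Lemma 1 gives $\mathcal L\gtrsim\theta$, which is Proposition C. ∎
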